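\documentclass[11pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb F_2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator*{\Av}{\mathbb E}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repeatedmain}{Theorem~\ref{thm:main}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\MainStatement}{%
The group \(\Gamma\) is finitely presented, residually finite and amenable.
If \(X\) is a Banach space of nontrivial type, or \(X=L_1\), then there is
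\(\beta=\beta(X)\) such that every Lipschitz map \(f:\Gamma\to X\) satisfies
\[
 \rho_f(t)=O\bigl((\log t)^{\beta}\bigr)\qquad(t\to\infty).
\]
In particular, \(\alpha_X(\Gamma)=0\).
For Hilbert space one can take \(\beta=4\).}

\title{Finitely Presented Amenable Groups with Zero Compression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F65; Secondary 20F05, 20F16, 46B85}
\keywords{Compression exponent, amenable group, finite presentation,
metabelian group, Kazhdan set, Rademacher type}

\begin{document}

\begin{abstract}
We construct a finitely presented amenable group whose compression exponent
is zero in Hilbert space, in \(L_1\), and in every Banach space of nontrivial
type. In fact, all its Lipschitz maps to these spaces have at most
polylogarithmic compression. The group is residually finite, and is an
extension of a locally finite group by \(\Z^3\).
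We also exhibit finitely presented metabelian linear groups \(G_d\) whose
Hilbert compression exponents lie between \(1/(2d+2)\) and \(2/d\).
Both upper bounds come from iterating a uniform Kazhdan estimate for rank-one
matrices, so no sequence of expanders or codes has to be built into the group.
The first group is shown to be finitely presented by a gluing lemma for powers
of a perfect group.
\end{abstract}

\maketitle

\section{Introduction}

Let \(G\) be an infinite group with a finite symmetric generating set, and let
\(|\cdot|\) be the word length. The \emph{compression} of a Lipschitz map
\(f\) from \(G\) to a Banach space \(X\) is the nondecreasing function
\[
 \rho_f(t)=\inf\bigl\{\|f(g)-f(h)\| : |g^{-1}h|\geq t\bigr\}.
\]
The map is a \emph{coarse embedding} if \(\rho_f\) is unbounded.
The \emph{compression exponent} \(\alpha_X(G)\) is the supremum of the numbers
\(\alpha\geq0\) for which some Lipschitz map satisfies
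\(\rho_f(t)\geq t^\alpha\) for all large \(t\).
For \(X=\ell_2\) we write \(\alpha(G)\).

This quasi-isometry invariant was introduced by Guentner and Kaminker
\cite{GK}. Amenable groups and linear groups embed coarsely in Hilbert space
\cite{BCV,GHW}, and the exponent measures how well they do so.
It equals \(1\) for polycyclic groups \cite{Tessera}, \(2/3\) for
\(\Z\wr\Z\) \cite{ANP}, and \(1/2\) for \((\Z/2\Z)\wr\Z^2\) \cite{NP}.
Arzhantseva, Dru\c tu and Sapir \cite{ADS} realized every value in \([0,1]\)
by non-amenable groups.

Arzhantseva, Guba and Sapir \cite{AGS} asked whether an amenable group can have
exponent less than \(1/2\). Austin \cite{Austin} answered this with solvable
groups whose exponent is zero in every \(L_p\), \(1\leq p<\infty\).
His proof uses the quotients of Hamming cubes by codes studied by Khot and Naor
\cite{KN}. Later, Olshanskii and Osin \cite{OO} and Bartholdi and Erschler
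\cite{BE} obtained amenable groups with arbitrarily slow compression.
Brieussel and Zheng \cite{BZ} realized all exponents by solvable groups of
derived length three.

These constructions insert an infinite sequence of finite groups or codes, one
for each scale, and none of them provides a finite presentation.
They leave the following question, which to our knowledge goes back to
\cite{Austin}: \emph{does every finitely presented amenable group have positive
Hilbert compression exponent?}
Without amenability the answer is negative, by Gromov's groups \cite{Gromov}
and Higman's embedding theorem, but that route does not preserve amenability.
New finitely presented amenable groups have appeared recently \cite{OpenAI};
we know of no compression estimates for them.

We answer the question negatively with an explicit group. Put
\[
 z_1=x,\qquad z_2=x+1,\qquad z_3=x^2+x+1,\qquad
 M=\F[x,(z_1z_2z_3)^{-1}].
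\]
The group \(Q=\langle z_1,z_2,z_3\rangle\cong\Z^3\) acts on \(M\) by
multiplication, and hence on the compact space \(\Omega=\Hom(M,\F)\) of
linear forms. Let \(P\) be the group of locally constant maps from \(\Omega\)
to the finite group \(S=\SL_5(\F)\), and set
\[
 \Gamma=P\rtimes Q.
\]

\begin{repeatedmain}
\MainStatement
\end{repeatedmain}

The upper bound comes from an idea of Jiang
\cite[Proposition~3.2 and Corollary~3.3]{Jiang}, who derives it from the
codistance criterion of Ershov and Jaikin-Zapirain \cite{EJ}.
In an additive matrix group, the rank-one matrices form a Kazhdan set whose
constant does not depend on the size of the matrices.
Jiang makes these matrices small in a rank metric, and concludes that certain
topological groups have only trivial unitary representations.
We make them short in a word metric, and apply the estimate repeatedly.
In \(\Gamma\), a rank-one matrix is a commutator of two elements from the
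preceding step. Each step therefore squares the dimension of an abelian
subgroup, while its displacement grows only by a constant factor.
To go beyond Hilbert space, we extend the estimate to spaces of nontrivial
type by a method of Lafforgue \cite{Lafforgue}; see
Proposition~\ref{prop:banach}.

Finite presentability is a separate matter. We show that the group of all maps
\(\F^I\to S\) is determined by its subgroups of maps that depend on at most
three coordinates. The three polynomials \(z_i\) and the point at infinity give
four ways of shrinking a space of rational functions, and any three coordinates
survive one of them. This is a nonabelian version of the device used by
Baumslag \cite{Baumslag} to present a metabelian group finitely; see
Lemma~\ref{lem:three} and Proposition~\ref{prop:fp}.

Rank-one tensors can also be made short by the Frobenius map.
This gives finitely presented metabelian groups
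\(G_d\leq\GL_2(\F(x_1,\ldots,x_d))\) with
\[
 \frac1{2d+2}\leq\alpha(G_d)\leq\frac2d;
\]
see Theorem~\ref{thm:metabelian} and Proposition~\ref{prop:lower}.
We know of no earlier metabelian group, and no earlier linear group, shown to
have exponent less than \(1/2\).

Two natural strengthenings are not proved here. We do not obtain a finitely
presented \emph{solvable} group of exponent zero. Nor do we obtain arbitrarily
slow compression: \(\Gamma\) has a Hilbert space embedding with compression at
least \((\log t)^{1/2-o(1)}\).

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:kazhdan} proves
the Kazhdan estimates. Section~\ref{sec:fp} presents \(\Gamma\) finitely, and
Section~\ref{sec:compression} completes the proof of the main theorem.
The metabelian groups are treated in Section~\ref{sec:metabelian}, and the
lower bounds in Section~\ref{sec:lower}.

\section*{Acknowledgments}

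This paper was written by an AI system and has not been refereed.
Ideas taken from earlier work are credited where they are used.

\section{Preliminaries}\label{sec:prelim}

Banach spaces are real, and representations on them are by linear isometries.
The symbol \(\Av\) denotes the uniform average over a finite set.
For a finite set \(H\), the space \(L_2(H;X)\) of maps \(\xi:H\to X\) has the
norm \((\Av_h\|\xi(h)\|^2)^{1/2}\).
Commutators are \([g,h]=ghg^{-1}h^{-1}\).

\subsection{Compression and finite subgroups}\label{sec:finite}

Changing the generating set or rescaling \(f\) affects our bounds only by
constant factors. We may therefore choose the generating set \(\Sigma\) freely
and assume that \(f\) is \(1\)-Lipschitz.

Maps to \(L_1=L_1[0,1]\) reduce to maps to Hilbert space.
For \(u\in L_1\), let \(Ju\in L_2([0,1]\times\R)\) be the function
\((s,r)\mapsto\mathbf 1_{r<u(s)}-\mathbf 1_{r<0}\).
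Then \(\|Ju-Ju'\|_2^2=\|u-u'\|_1\).
Word distances are integers, so for a \(1\)-Lipschitz map \(f:G\to L_1\) the
map \(J\circ f\) is again \(1\)-Lipschitz, and
\begin{equation}\label{eq:L1}
 \rho_f=(\rho_{J\circ f})^2.
\end{equation}

Let \(f:G\to X\) be \(1\)-Lipschitz and let \(H\leq G\) be finite.
The group \(H\) acts on \(L_2(H;X)\) by \((\pi(h)\xi)(g)=\xi(gh)\).
Take \(\xi=f|_H\), and define the \emph{displacement}
\begin{equation}\label{eq:D}
 D(h)=\|\pi(h)\xi-\xi\|
 =\Bigl(\Av_{g\in H}\|f(gh)-f(g)\|^2\Bigr)^{1/2}\qquad(h\in H).
\end{equation}
It satisfies
\begin{equation}\label{eq:D-properties}
 D(hh')\leq D(h)+D(h'),\qquad D(h^{-1})=D(h),\qquad
 \rho_f(|h|)\leq D(h)\leq|h|.
\end{equation}

\begin{lemma}\label{lem:count}
Put \(c=1/\log_2(|\Sigma|+1)\). If \(A\subseteq H\) has \(2^n\) elements, then
\[
 \rho_f(cn)\leq\max_{a\in A}D(a).
\]
\end{lemma}

\begin{proof}
A ball of integer radius \(t\) has at most \((|\Sigma|+1)^t\) elements.
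Hence some \(a\in A\) has \(|a|\geq cn\), and
\eqref{eq:D-properties} applies.
\end{proof}

\subsection{Type and the Walsh transform}

A Banach space \(X\) has \emph{nontrivial type} if there are \(p\in(1,2]\) and
\(T<\infty\) such that, for all \(k\) and all \(u_1,\ldots,u_k\in X\),
\[
 \Bigl(\Av_{w\in\F^k}\Bigl\|\sum_{i=1}^k(-1)^{w_i}u_i\Bigr\|^2\Bigr)^{1/2}
 \leq T\Bigl(\sum_{i=1}^k\|u_i\|^p\Bigr)^{1/p}.
\]
All uniformly convex spaces have this property, including \(L_p\) for
\(1<p<\infty\).

Let \(h_k(X)\leq1\) be the norm on \(L_2(\F^k;X)\) of the operator
\(u\mapsto\widehat u\), where
\[
 \widehat u(w)=\Av_{v\in\F^k}(-1)^{w^{\mathsf T}v}u(v).
\]
Fubini's theorem gives
\begin{equation}\label{eq:fubini}
 h_{k+l}(X)\leq h_k(X)h_l(X),\qquad h_k\bigl(L_2(H;X)\bigr)\leq h_k(X).
\end{equation}
The next lemma is a weak form of a theorem of Bourgain \cite{Bourgain}.

\begin{lemma}\label{lem:walsh}
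If \(X\) has nontrivial type, then \(\sum_k h_k(X)<\infty\).
\end{lemma}

\begin{proof}
With \(e_1,\ldots,e_k\) the standard basis of \(\F^k\), we have
\[
 \widehat u(w)=\Av_v\,(-1)^{w^{\mathsf T}v}\,
 \frac1k\sum_{i=1}^k(-1)^{w_i}u(v+e_i).
\]
The triangle inequality, the type inequality and Jensen's inequality give
\[
 \|\widehat u\|
 \leq\frac Tk\Av_v\Bigl(\sum_{i=1}^k\|u(v+e_i)\|^p\Bigr)^{1/p}
 \leq Tk^{1/p-1}\|u\|.
\]
Thus \(h_k(X)<1\) for some \(k\), and \eqref{eq:fubini} yields exponential
decay.
\end{proof}

\subsection{Windows and the group \texorpdfstring{\(\Gamma\)}{Gamma}}

For a finite-dimensional subspace \(V\subset M\), let \(P(V)\) be the group of
maps \(\Omega\to S\) whose value at \(\omega\) depends only on \(\omega|_V\).
Let \(B(V)\) be the algebra of maps \(\Omega\to\F\) with the same property.
Every linear form on \(V\) extends to \(M\). Hence \(P(V)\cong S^{V^*}\) and
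\(\dim B(V)=2^{\dim V}\). If \(V\cap V'=0\), multiplication gives
\begin{equation}\label{eq:tensor}
 B(V)\otimes B(V')\cong B(V\oplus V').
\end{equation}
The group \(P\) is the directed union of the finite groups \(P(V)\).
Thus \(\Gamma\) is an extension of a locally finite group by an abelian group,
and is amenable.

The actions of \(Q\) are given by \((q\cdot\omega)(m)=\omega(q^{-1}m)\) and
\((q\cdot a)(\omega)=a(q^{-1}\cdot\omega)\) for \(a\in P\).
With these conventions, \(qP(V)q^{-1}=P(qV)\) in \(\Gamma\).

Let \(W_n\) be the space of polynomials in \(\F[x]\) of degree less than \(n\).
A \emph{window} is a subspace of \(M\) of the form \(qW_n\), with \(q\in Q\)
and \(n\geq1\). Every finite subset of \(M\) lies in a window.

\begin{lemma}\label{lem:windows}
A window of dimension \(n\) equals \(qW_n\) for a unique \(q\in Q\).
Every window \(V\) of dimension \(n\geq5\) properly contains four windows
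\(V_1,\ldots,V_4\) such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the natural map \(V\to\prod_{i=1}^4V/V_i\) is onto;
\item each \(V_i\cap V_j\) is a window;
\item every window properly contained in \(V\) lies in some \(V_i\).
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that \(qW_m\subseteq W_n\) with \(q\in Q\). Then \(q\) is a polynomial,
so it is a product of nonnegative powers of the \(z_i\), and
\(\deg q+m\leq n\). For \(m=n\) this forces \(q=1\), which proves uniqueness.

For the second assertion we may assume that \(V=W_n\). Put
\[
 V_i=z_iW_{n-\deg z_i}\quad(i=1,2,3),\qquad V_4=W_{n-1}.
\]
By the Chinese remainder theorem, the subspace \(W_4\subseteq V_4\) maps onto
\(\prod_{i\leq3}V/V_i\). This gives (i).
The pairwise intersections are \(z_iz_jW_{n-\deg(z_iz_j)}\) and
\(z_iW_{n-1-\deg z_i}\). They have dimension at least \(n-3\), which gives
(ii). Finally, let \(qW_m\subsetneq W_n\). Either some \(z_i\) divides \(q\),
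and then \(qW_m\subseteq V_i\), or \(q=1\), and then \(qW_m\subseteq V_4\).
\end{proof}

\section{Kazhdan estimates for binary matrix groups}\label{sec:kazhdan}

In this section \(A=(\Mat_{r\times s}(\F),+)\), and \(\pi\) is a
representation of \(A\) on a Banach space \(Y\). For \(\xi\in Y\), put
\[
 \delta=\max_{v\in\F^r,\ w\in\F^s}\|\pi(vw^{\mathsf T})\xi-\xi\|,
 \qquad
 \zeta=\xi-\Av_{N\in A}\pi(N)\xi.
\]
Then \(\pi(N)\zeta-\zeta=\pi(N)\xi-\xi\) for all \(N\), and
\(\Av_N\pi(N)\zeta=0\). In particular,
\begin{equation}\label{eq:zeta}
 \max_{N\in A}\|\pi(N)\xi-\xi\|\leq2\|\zeta\|.
\end{equation}
We shall bound \(\|\zeta\|\) by a multiple of \(\delta\), independently of
\(r\) and \(s\). The Hilbert space case is Jiang's estimate
\cite[Corollary~3.3]{Jiang} reduced modulo \(2\), and we recall its proof.

\begin{proposition}\label{prop:hilbert}
If \(Y\) is a Hilbert space, then \(\|\zeta\|\leq\delta\).
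\end{proposition}

\begin{proof}
Decompose \(\zeta\) orthogonally as \(\sum_{\Theta\neq0}\zeta_\Theta\), where
\(\Theta\) runs through \(A\) and \(vw^{\mathsf T}\) acts on \(\zeta_\Theta\)
by the sign \((-1)^{v^{\mathsf T}\Theta w}\).
Suppose that row \(i\) of \(\Theta\) is nonzero.
In each pair \(\{v,v+e_i\}\), at least one vector has
\(v^{\mathsf T}\Theta\neq0\). For such a vector, half of all \(w\) give the
sign \(-1\). Hence
\[
 \delta^2\geq\Av_{v,w}\|\pi(vw^{\mathsf T})\zeta-\zeta\|^2
 \geq\sum_{\Theta\neq0}\tfrac14\cdot4\|\zeta_\Theta\|^2=\|\zeta\|^2.
 \qedhere
\]
\end{proof}

In a general Banach space the components \(\zeta_\Theta\) need not be
orthogonal in any useful sense. Instead, we compare the averages of a matrix
coefficient over two consecutive ranks. This use of the Fourier transform
follows Lafforgue's proof of strong Banach property (T) \cite{Lafforgue}.

\begin{proposition}\label{prop:banach}
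Suppose that \(k_0\geq1\) satisfies
\(\sum_{k\geq k_0}\bigl(2h_k(Y)+2^{1-k}\bigr)\leq1/2\).
Then \(\|\zeta\|\leq2k_0\delta\).
\end{proposition}

\begin{proof}
Choose \(\lambda\in Y^*\) with \(\|\lambda\|\leq1\) and
\(\lambda(\zeta)=\|\zeta\|\), and put \(F(N)=\lambda(\pi(N)\zeta)\).
For \(0\leq k\leq\min(r,s)\), let \(c_k\) be the average of \(F\) over the
matrices of rank \(k\). Then \(|c_k|\leq\|\zeta\|\).
A matrix of rank \(k\) is a sum of \(k\) matrices of rank one, so
\begin{equation}\label{eq:small-rank}
 c_k\geq\|\zeta\|-k\delta.
\end{equation}

Let \(1\leq k<\min(r,s)\). For \(v,w\in\F^k\), consider the matrices
\[
 N_v=\begin{pmatrix}1_k&v\\0&0\end{pmatrix},\qquad
 N'_w=\begin{pmatrix}0&0\\w^{\mathsf T}&0\end{pmatrix}
\]
of size \(k+1\), padded with zeros to size \(r\times s\).
Their sum has rank \(k\) if \(w^{\mathsf T}v=0\), and rank \(k+1\) otherwise.
Fix \(g\in\GL_r(\F)\) and \(g'\in\GL_s(\F)\), and set
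\[
 u(v)=\pi(gN_vg')\zeta,\qquad \lambda_w=\lambda\circ\pi(gN'_wg').
\]
Then \(F(g(N_v+N'_w)g')=\lambda_w(u(v))\), and therefore
\[
 \Bigl|\Av_{v,w}(-1)^{w^{\mathsf T}v}F\bigl(g(N_v+N'_w)g'\bigr)\Bigr|
 =\Bigl|\Av_w\lambda_w\bigl(\widehat u(w)\bigr)\Bigr|
 \leq h_k(Y)\|\zeta\|.
\]
Now average over \(g\) and \(g'\). The group \(\GL_r(\F)\times\GL_s(\F)\) is
transitive on the matrices of each rank, and \(w^{\mathsf T}v=0\) has
probability \((1+2^{-k})/2\). We obtain
\[
 \Bigl|\frac{1+2^{-k}}2\,c_k-\frac{1-2^{-k}}2\,c_{k+1}\Bigr|
 \leq h_k(Y)\|\zeta\|,
\]
whence
\[
 |c_k-c_{k+1}|\leq\bigl(2h_k(Y)+2^{1-k}\bigr)\|\zeta\|.
\]
Use \eqref{eq:small-rank} for ranks up to \(k_0\), and this inequality for the
larger ranks. It follows that \(c_k\geq\|\zeta\|/2-k_0\delta\) for every \(k\).
But \(\Av_NF(N)=0\) is a convex combination of the \(c_k\).
Thus \(\|\zeta\|\leq2k_0\delta\).
\end{proof}

We now apply these estimates to the displacement \(D\) defined in
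\eqref{eq:D}.

\begin{corollary}\label{cor:tensor}
For every Banach space \(X\) of nontrivial type there is \(C_X\geq1\) with the
following property, and \(C_X=2\) if \(X\) is a Hilbert space.
Let \(f:G\to X\), \(H\) and \(D\) be as in Section~\ref{sec:finite}.
Let \(U_1,\ldots,U_k\) be finite-dimensional vector spaces over \(\F\), and let
\(\sigma:U_1\otimes\cdots\otimes U_k\to H\) be a group homomorphism. Then
\[
 \max_N D(\sigma(N))
 \leq C_X^{\,k-1}\max_{u_i\in U_i}D\bigl(\sigma(u_1\otimes\cdots\otimes u_k)\bigr).
\]
\end{corollary}

\begin{proof}
For \(k=2\), apply \eqref{eq:zeta} and Proposition~\ref{prop:hilbert} or
Proposition~\ref{prop:banach} to the representation \(\pi\circ\sigma\) on
\(Y=L_2(H;X)\). By \eqref{eq:fubini} and Lemma~\ref{lem:walsh}, the integer
\(k_0\) can be chosen in terms of \(X\) alone, and \(C_X=4k_0\) works.
For \(k>2\), apply this case to \(U_1\otimes(U_2\otimes\cdots\otimes U_k)\).
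Then use induction for each homomorphism \(N\mapsto\sigma(u_1\otimes N)\).
\end{proof}

\section{Gluing and finite presentability}\label{sec:fp}

Only one property of \(S=\SL_5(\F)\) is needed in this section:
it is perfect and has trivial Schur multiplier \cite{Atlas}, that is,
\(H_1(S,\Z)=H_2(S,\Z)=0\).
By the K\"unneth formula, the same holds for every finite power of \(S\).
Consequently, a surjection from a perfect group onto such a power is an
isomorphism as soon as its kernel is central.

The following lemma is in the spirit of the presentations of Steinberg groups
by relations of bounded degree due to Krsti\'c and McCool \cite{KM}.

\begin{lemma}\label{lem:three}
Let \(I\) be a nonempty finite set. For \(J\subseteq I\), let \(P_J\) be the
group of maps \(\F^I\to S\) that depend only on the coordinates in \(J\).
\begin{enumerate}[label=\textup{(\alph*)}]
\item If \(J\neq\varnothing\), then \(P_J\) is generated by the groups
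\(P_{\{i\}}\) with \(i\in J\).
\item Let \(\phi_J:P_J\to H\), for \(|J|\leq3\), be homomorphisms to a group
\(H\) that are compatible with inclusions. Then they extend to a homomorphism
\(P_I\to H\).
\end{enumerate}
\end{lemma}

\begin{proof}
For \(s\in S\) and \(Z\subseteq\F^I\), let \(s^Z\) be the map equal to \(s\) on
\(Z\) and to \(1\) elsewhere. Then \([s^Z,t^{Z'}]=[s,t]^{Z\cap Z'}\).
Since \(S\) is perfect, the groups \(P_{\{i\}}\), \(i\in J\), generate \(s^Z\)
whenever \(Z\) is obtained by fixing the coordinates in \(J\).
This proves (a).

Let \(\widetilde P\) be the free product of the groups \(P_J\), \(|J|\leq3\),
modulo the identifications given by their inclusions.
Let \(\theta:\widetilde P\to P_I\) be the natural map.
By (a), \(\theta\) is onto and \(\widetilde P\) is generated by the groups
\(P_{\{i\}}\). In particular \(\widetilde P\) is perfect.
To prove (b), it suffices to show that \(\ker\theta\) is central.

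For \(i\in I\) and \(\varepsilon\in\F\), let
\(N_{i,\varepsilon}\leq\widetilde P\) be generated by those elements of the
groups \(P_{\{i,j\}}\), \(j\in I\), that are supported on
\(\{y:y_i=\varepsilon\}\).
A generator of \(N_{i,0}\) and a generator of \(N_{i,1}\) lie in a common group
\(P_{\{i,j,j'\}}\), where they have disjoint supports.
Thus \(N_{i,0}\) and \(N_{i,1}\) commute.
Every element of \(P_{\{j\}}\) splits in \(P_{\{i,j\}}\) as a product of one
generator of each kind. Hence
\begin{equation}\label{eq:central-product}
 \widetilde P=N_{i,0}N_{i,1},
\end{equation}
and both factors are normal.

Enumerate \(I=\{1,\ldots,n\}\). For \(y\in\F^I\), define the normal subgroups
\[
 K_y=\prod_{i\in I}N_{i,\,y_i+1},\qquad
 L_y=\bigl[\cdots[[N_{1,y_1},N_{2,y_2}],N_{3,y_3}],\ldots,N_{n,y_n}\bigr].
\]
Since \(L_y\) is contained in every \(N_{i,y_i}\), it commutes with \(K_y\).
Commutators of normal subgroups distribute over products.
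As \(\widetilde P\) is perfect, \eqref{eq:central-product} therefore gives
\(\widetilde P=\prod_yL_y\).

Modulo \(K_y\), each \(a\in P_{\{i\}}\) is congruent to the constant map
\(a(y)\in P_\varnothing\). So every element of \(\widetilde P\) has the form
\(ks\) with \(k\in K_y\) and \(s\in P_\varnothing=S\).
All maps in \(\theta(K_y)\) take the value \(1\) at \(y\), so
\(\theta(ks)(y)=s\). It follows that \(\ker\theta\leq K_y\).
Thus \(\ker\theta\) commutes with every \(L_y\), and is central.
\end{proof}

\begin{corollary}\label{cor:four}
Let \(V\) and \(V_1,\ldots,V_4\) be as in Lemma~\ref{lem:windows}.
The groups \(P(V_i)\) generate \(P(V)\).
Homomorphisms \(\phi_i:P(V_i)\to H\) that agree on the groups
\(P(V_i\cap V_j)\) extend to a homomorphism \(P(V)\to H\).
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:windows}(i), we can choose subspaces
\(V'_i\subseteq\bigcap_{j\neq i}V_j\) that map isomorphically onto \(V/V_i\).
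With \(V'_0=\bigcap_iV_i\), we have
\[
 V=V'_0\oplus V'_1\oplus\cdots\oplus V'_4,\qquad
 V_i=\bigoplus_{j\neq i}V'_j.
\]
Take a basis \(I\) of \(V\) adapted to this decomposition, and identify
\(P(V)\) with \(P_I\). Each \(V_i\) is spanned by the basis vectors that it
contains, and each basis vector lies outside at most one \(V_i\).
Hence every \(J\subseteq I\) with \(|J|\leq3\) is contained in some \(V_i\).
Let \(\phi_J\) be the restriction of \(\phi_i\) to \(P_J\).
By hypothesis it does not depend on the choice of \(i\).
Lemma~\ref{lem:three}(b) extends the maps \(\phi_J\) to \(P(V)\).
By Lemma~\ref{lem:three}(a), the extension agrees with each \(\phi_i\), and the
groups \(P(V_i)\) generate \(P(V)\).
\end{proof}

This reduces all relations of \(P\) to windows of dimension at most four, and
these windows form only four orbits under \(Q\).

\begin{proposition}\label{prop:fp}
The group \(\Gamma\) is finitely presented. It is generated by
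\[
 \Sigma=P(W_4)\cup\{z_1^{\pm1},z_2^{\pm1},z_3^{\pm1}\}.
\]
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:four} and induction on the dimension, \(P\) is generated
by the groups \(P(V)\) for windows \(V\) of dimension at most four.
Each of these is conjugate under \(Q\) to a subgroup of \(P(W_4)\).
Thus \(\Sigma\) generates \(\Gamma\).

Let \(\widetilde\Gamma\) be the quotient of the free product \(P(W_4)*Q\) by
the relations
\begin{equation}\label{eq:relations}
 qaq^{-1}=q\cdot a
 \qquad\bigl(1\leq n\leq4,\quad a\in P(W_n),\quad q\in Q,\quad
 qW_n\subseteq W_4\bigr).
\end{equation}
There are finitely many of them, because \(q\) lies in the finite set \(W_4\).
Hence \(\widetilde\Gamma\) is finitely presented, and it maps onto \(\Gamma\).

For a window \(V=qW_n\) with \(n\leq4\), define
\(\phi_V:P(V)\to\widetilde\Gamma\) by
\[
 \phi_V(q\cdot a)=qaq^{-1}\qquad(a\in P(W_n)).
\]
This is well defined, since \(V\) determines \(q\).
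Suppose that \(V'=q'W_m\subseteq V\). Then \(q^{-1}q'W_m\subseteq W_4\), and
\eqref{eq:relations} gives, for \(a\in P(W_m)\),
\[
 \phi_V(q'\cdot a)=q\,\bigl((q^{-1}q')\cdot a\bigr)\,q^{-1}
 =q'a{q'}^{-1}=\phi_{V'}(q'\cdot a).
\]
So these homomorphisms are compatible with inclusions.

Let \(n\geq5\), and assume that compatible homomorphisms have been defined for
all windows of dimension less than \(n\).
Let \(V\) be a window of dimension \(n\).
By Lemma~\ref{lem:windows}(ii), the four maps \(\phi_{V_i}\) agree on the
groups \(P(V_i\cap V_j)\). Corollary~\ref{cor:four} extends them to a
homomorphism \(\phi_V\). By Lemma~\ref{lem:windows}(iii), it is compatible with
every smaller window contained in \(V\). This completes the induction.

Every finite subset of \(M\) lies in a window, so the maps \(\phi_V\) define a
homomorphism \(\phi:P\to\widetilde\Gamma\).
The identity \(\phi(q\cdot a)=q\phi(a)q^{-1}\) holds for windows of dimension
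at most four, and hence on all of \(P\).
Thus \(aq\mapsto\phi(a)q\) is a homomorphism \(\Gamma\to\widetilde\Gamma\).
The composite \(\widetilde\Gamma\to\Gamma\to\widetilde\Gamma\) fixes the
generators. Therefore the surjection \(\widetilde\Gamma\to\Gamma\) is
injective.
\end{proof}

\begin{proposition}\label{prop:rf}
The group \(\Gamma\) is residually finite.
\end{proposition}

\begin{proof}
Elements outside \(P\) survive in finite quotients of \(Q\).
Let \(1\neq a\in P(qW_n)\), and choose an irreducible polynomial
\(u\in\F[x]\) of degree at least \(\max(n,3)\).
Then \(M/uM\) is a finite field, and \(qW_n\) maps injectively into it.
Hence every linear form on \(qW_n\) extends to an element of the finite
\(Q\)-invariant set \(\Omega_u=\{\omega\in\Omega:\omega(uM)=0\}\).
Restriction to \(\Omega_u\) defines a homomorphism
\(\Gamma\to S^{\Omega_u}\rtimes\Sym(\Omega_u)\) under which \(a\) survives.
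\end{proof}

\section{Commutators and the compression of
\texorpdfstring{\(\Gamma\)}{Gamma}}\label{sec:compression}

For \(b\in B(V)\) and distinct \(i,j\in\{1,\ldots,5\}\), let
\(E_{ij}(b)\in P(V)\) be the map whose value at \(\omega\) is the elementary
matrix with \(b(\omega)\) in position \((i,j)\).
For distinct \(i,j,l\), we have
\begin{equation}\label{eq:steinberg}
 E_{ij}(b+b')=E_{ij}(b)E_{ij}(b'),\qquad
 E_{ij}(bb')=[E_{il}(b),E_{lj}(b')].
\end{equation}
Computing products by commutators is a familiar tool in circuit complexity
\cite{Barrington,BenOrCleve}. Here the products are exactly the rank-one
tensors in \eqref{eq:tensor}, and the Kazhdan estimate controls arbitrary sums
of them at no further cost in the number of summands.

\begin{proposition}\label{prop:doubling}
Let \(X\) have nontrivial type, and let \(f:\Gamma\to X\) be \(1\)-Lipschitz
with respect to \(\Sigma\). With \(c\) as in Lemma~\ref{lem:count},
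\[
 \rho_f\bigl(c\,2^{2^k}\bigr)\leq2(8C_X)^k\qquad(k\geq0).
\]
\end{proposition}

\begin{proof}
Fix \(k\), and let \(D\) be the displacement on the finite subgroup
\(H=P(W_{2^k})\). For \(0\leq s\leq k\), put
\[
 \delta_s=\max\bigl\{D(E_{ij}(b)) :
 i\neq j,\quad 0\leq m\leq2^k-2^s,\quad b\in B(x^mW_{2^s})\bigr\}.
\]
The elements that occur in \(\delta_0\) lie in \(x^mP(W_1)x^{-m}\), where
\(m<2^k\) and \(x=z_1\). Their length is at most \(2m+1\), so
\(\delta_0\leq2^{k+1}\).

Let \(s<k\) and \(0\leq m\leq2^k-2^{s+1}\). Then
\[
 x^mW_{2^{s+1}}=V\oplus V',\qquad
 V=x^mW_{2^s},\quad V'=x^{m+2^s}W_{2^s}.
\]
For \(b\in B(V)\) and \(b'\in B(V')\), formulas \eqref{eq:D-properties} and
\eqref{eq:steinberg} give \(D(E_{ij}(bb'))\leq4\delta_s\).
Apply Corollary~\ref{cor:tensor} to the homomorphism
\[
 E_{ij}:B(V)\otimes B(V')\cong B(V\oplus V')\longrightarrow H.
\]
We obtain \(\delta_{s+1}\leq4C_X\delta_s\), and consequently
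\[
 \delta_k\leq(4C_X)^k\,2^{k+1}=2(8C_X)^k.
\]
The subgroup \(E_{12}(B(W_{2^k}))\) has \(2^n\) elements, where
\(n=\dim B(W_{2^k})=2^{2^k}\). Lemma~\ref{lem:count} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:main}
\MainStatement
\end{theorem}

\begin{proof}
Amenability was noted in Section~\ref{sec:prelim}.
Finite presentability and residual finiteness are
Propositions~\ref{prop:fp} and~\ref{prop:rf}.

Let \(X\) have nontrivial type, and assume that \(f\) is \(1\)-Lipschitz.
Given \(t\geq2\), choose the least \(k\geq0\) with \(c\,2^{2^k}\geq t\).
Then \(2^k\leq2\log_2(t/c)\).
Since \(\rho_f\) is nondecreasing, Proposition~\ref{prop:doubling} gives
\[
 \rho_f(t)\leq2\bigl(2\log_2(t/c)\bigr)^{\beta},
 \qquad \beta=3+\log_2C_X.
\]
For Hilbert space, \(C_X=2\) and \(\beta=4\).
By \eqref{eq:L1}, the value \(\beta=8\) works for \(L_1\).
\end{proof}

\begin{remark}
The proof uses upper bounds on word lengths and the order of a subgroup, but
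no lower bound on the length of any particular element.
It therefore applies to every finitely generated group that contains
\(\Gamma\), whatever the distortion: include \(\Sigma\) in the generating set
and adjust \(c\). The same is true of the upper bound in the next section.
\end{remark}

\section{Metabelian groups}\label{sec:metabelian}

Fix \(d\geq1\). Let \(U\subset\F[x_1,\ldots,x_d]\) be the space of polynomials
of degree at most one in each variable, so that \(\dim U=2^d\).
Let \(Q_d\) be the multiplicative subgroup of \(\F(x_1,\ldots,x_d)\) generated
by \(U\setminus\{0\}\), and let \(M_d\) be the additive span of \(Q_d\).
Define
\[
 G_d=\left\{\begin{pmatrix}q&m\\0&1\end{pmatrix} :
 q\in Q_d,\ m\in M_d\right\}\cong M_d\rtimes Q_d.
\]
Write \(\tau(m)\) for the element with \(q=1\), and identify \(Q_d\) with the
subgroup where \(m=0\). Then \(q\tau(1)q^{-1}=\tau(q)\).
Thus \(G_d\) is generated by \(\tau(1)\), the nonzero elements of \(U\), and
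their inverses.

We use the following criterion of Bieri and Strebel \cite{BS}.
Let \(Q'\) be a finitely generated abelian group and let \(M'\) be a finitely
generated \(\Z Q'\)-module. Suppose that, for every nonzero homomorphism
\(\chi:Q'\to\R\), the module \(M'\) is finitely generated over the monoid ring
of \(\{\chi\geq0\}\) or over that of \(\{\chi\leq0\}\).
Then \(M'\rtimes Q'\) is finitely presented.

\begin{theorem}\label{thm:metabelian}
The metabelian linear group \(G_d\) is finitely presented.
If \(X\) has nontrivial type, then
\[
 \alpha_X(G_d)\leq\frac{1+\log_2C_X}{d}.
\]
In particular, \(\alpha(G_d)\leq2/d\) and \(\alpha_{L_1}(G_d)\leq4/d\).
\end{theorem}

\begin{proof}
Let \(\chi:Q_d\to\R\) be nonzero, and choose \(u\in U\setminus\{0,1\}\) with
\(\chi(u)\neq0\). The three elements \(1\), \(u\), \(1+u\) of \(Q_d\) have sum
zero, and their values under \(\chi\) are not all equal.
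So the minimum or the maximum of these values is attained exactly once.
Replacing \(\chi\) by \(-\chi\) if necessary, assume that it is the minimum.
Dividing by the element that attains it gives \(1=q'+q''\) with
\(\chi(q'),\chi(q'')>0\).
For any \(q\in Q_d\) and large \(n\), the expansion of \(q=q(q'+q'')^n\)
involves only elements on which \(\chi\geq0\).
Hence \(1\) generates \(M_d\) over the monoid ring of \(\{\chi\geq0\}\), and
the criterion applies.

For \(k\geq1\), let \(A_k\subset M_d\) be the space of polynomials of degree
less than \(2^k\) in each variable. Squaring is \(\F\)-linear, so there is a
linear map
\[
 U^{\otimes k}\longrightarrow A_k,\qquad
 u_0\otimes\cdots\otimes u_{k-1}\longmapsto\prod_{j=0}^{k-1}u_j^{2^j}.
\]
By uniqueness of binary expansions, it matches the monomial bases of the two
spaces. It is therefore an isomorphism, and \(\dim A_k=2^{dk}\).
A nonzero pure tensor is sent to an element \(q\in Q_d\) of length at most
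\(2^k-1\). Hence \(\tau(q)=q\tau(1)q^{-1}\) has length at most \(2^{k+1}\).

Let \(f:G_d\to X\) be \(1\)-Lipschitz, and take \(H=\tau(A_k)\).
Corollary~\ref{cor:tensor} and Lemma~\ref{lem:count} give
\[
 \rho_f(c\,2^{dk})\leq C_X^{\,k-1}2^{k+1}\leq2(2C_X)^k.
\]
For \(t\geq1\), the least \(k\geq1\) with \(c\,2^{dk}\geq t\) satisfies
\(2^k\leq2(t/c)^{1/d}\).
Thus \(\rho_f(t)=O\bigl(t^{(1+\log_2C_X)/d}\bigr)\).
The last assertion follows from \(C_{\ell_2}=2\) and \eqref{eq:L1}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

The usual embedding by F\o lner sets \cite{BCV,Tessera} shows that both upper
bounds have the right form.

\begin{lemma}\label{lem:folner}
Let \(G=N\rtimes Q'\), where \(Q'\) is free abelian with basis
\(z_1,\ldots,z_m\). Suppose that \(G\) is generated by the \(z_i^{\pm1}\) and a
finite symmetric set \(\Sigma_0\subseteq N\). Put
\[
 T_n=\{z_1^{a_1}\cdots z_m^{a_m} : 0\leq a_i<n\}.
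\]
For each \(n\), let \(N_n\leq N\) be a finite subgroup containing
\(q^{-1}\Sigma_0q\) for all \(q\in T_n\), and suppose that all elements of
\(T_nN_n\) have length at most \(R_n\).
Then there is a Lipschitz map \(f:G\to\ell_2\) such that
\[
 \rho_f(2R_{2^j}+1)\geq2^{j/2}/j\qquad(j\geq1).
\]
\end{lemma}

\begin{proof}
Put \(\Phi_j=T_{2^j}N_{2^j}\). Then \(s\Phi_j=\Phi_j\) for \(s\in\Sigma_0\),
and \(|z_i^{\pm1}\Phi_j\mathbin{\triangle}\Phi_j|=2^{1-j}|\Phi_j|\). Define
\[
 f(g)=\bigoplus_{j\geq1}\frac{2^{j/2}}{j\,|\Phi_j|^{1/2}}
 \bigl(\mathbf 1_{g\Phi_j}-\mathbf 1_{\Phi_j}\bigr)
 \in\bigoplus_{j\geq1}\ell_2(G).
\]
We have
\[
 \|f(g)-f(h)\|^2
 =\sum_{j\geq1}\frac{2^j}{j^2}\,
 \frac{|g^{-1}h\Phi_j\mathbin{\triangle}\Phi_j|}{|\Phi_j|}
 \leq|g^{-1}h|\sum_{j\geq1}\frac2{j^2}.
\]
So \(f\) is well defined and Lipschitz.
If \(|g^{-1}h|>2R_{2^j}\), then \(g^{-1}h\Phi_j\) and \(\Phi_j\) are disjoint,
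and the \(j\)-th term of the sum is \(2^{j+1}/j^2\).
\end{proof}

\begin{proposition}\label{prop:lower}
There are a Lipschitz map \(f:\Gamma\to\ell_2\) and a constant \(c'>0\) such
that \(\rho_f(t)\geq c'\sqrt{\log t}/\log\log t\) for all large \(t\).
Moreover, \(\alpha(G_d)\geq1/(2d+2)\).
\end{proposition}

\begin{proof}
For \(\Gamma\), put \(\Delta=z_1z_2z_3\), and take \(\Sigma_0=P(W_4)\) and
\(N_n=P(\Delta^{-n}W_{4n+4})\).
If \(q\in T_n\), then \(\Delta^n/q\) is a polynomial of degree at most \(4n\).
Hence \(q^{-1}\Sigma_0q=P(q^{-1}W_4)\leq N_n\).

To bound lengths, consider \(P(W_r)\).
The indicator function of a point of \(W_r^*\) is a product
\(b_0\cdots b_{r-1}\) with \(b_m\in B(x^mW_1)\).
Each \(E_{ij}(b_m)\) has length at most \(2r\).
By \eqref{eq:steinberg} and induction on the number of factors,
\(E_{ij}(b_0\cdots b_{r-1})\) has length at most \(2r\cdot4^r\).
Since the elementary matrices generate \(S\), every element of \(P(W_r)\) is a
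product of at most \(|S|\,2^r\) elements of this kind.
Now \(N_n\) is the conjugate of \(P(W_{4n+4})\) by \(\Delta^{-n}\).
So we can take \(R_n=K^n\) for a constant \(K\), and
Lemma~\ref{lem:folner} gives the first assertion.

For \(G_d\), the irreducible polynomials \(z_1,\ldots,z_m\) in \(U\) form a
basis of \(Q_d\). Indeed, factorization is unique, and every factor of a
nonzero element of \(U\) lies in \(U\).
Let \(\Delta\) be their product and let \(\kappa\) be its total degree.
Take \(\Sigma_0=\{\tau(1)\}\) and
\[
 N_n=\bigl\{\tau(\Delta^{-n}u) :
 u\in\F[x_1,\ldots,x_d],\ \deg u\leq\kappa n\bigr\}.
\]
This group contains \(q^{-1}\tau(1)q=\tau(q^{-1})\) for all \(q\in T_n\).
Each of its elements is a product of at most \((\kappa n+1)^d\) elements
\(\tau(q)\), where \(q\in Q_d\) is a monomial times \(\Delta^{-n}\) and has
length \(O(n)\). So we can take \(R_n=O(n^{d+1})\).
Lemma~\ref{lem:folner} then gives a Lipschitz map with compression at least a
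constant multiple of \(t^{1/(2d+2)}/\log t\).
\end{proof}

\end{document}
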